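\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Complete constant scalar curvature K\"ahler metrics\\ on stable pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $D$ be a smooth connected divisor in a polarised manifold $X$. We prove
that if the pair $(X,D)$ and the divisor $D$ are both uniformly K-stable, then
$X\setminus D$ carries a complete constant scalar curvature K\"ahler metric of
Poincar\'e type. This gives a uniform version of the existence statement
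conjectured by Donaldson and Sz\'ekelyhidi for the pieces of an unstable
variety. The same holds in any K\"ahler class when the two Mabuchi functionals
are coercive. The metric is a limit of cone metrics whose angle tends to zero,
and the main step is an estimate along the cusp which needs no symmetry.
\end{abstract}

\section{Introduction}

A polarised manifold with no canonical metric is expected to fall apart into
pieces which do have one, much as an unstable vector bundle is built from
stable sheaves. For toric varieties this picture was proposed by
Donaldson~\cite{Don02} and developed by Sz\'ekelyhidi~\cite{Sz08}, whose optimal
destabilising convex function tells us where to cut the moment polytope. A
piece is then a pair $(X,D)$, with $D$ coming from the new faces, and a stable
piece should carry a complete extremal metric on $X\setminus D$. The version of
this conjecture for pairs without symmetry is in
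Sz\'ekelyhidi~\cite[Section 3.1.2]{Sz06}.

On compact manifolds the existence problem for constant scalar curvature
K\"ahler (cscK) metrics is now well understood. Chen-Cheng~\cite{CC1,CC2} showed
that coercivity of the Mabuchi functional is sufficient. After work of
Li~\cite{Li}, Boucksom-Jonsson~\cite{BJ} and Darvas-Zhang~\cite{DZ},
Trusiani~\cite{Tru} showed that uniform K-stability is sufficient. According to
Liu~\cite{Liu} the uniformity cannot be dropped, and Tian-Zhang~\cite{TZ} found
that his example breaks into two complete cscK pieces with cusps.

Much less is known about the pieces themselves. There are the K\"ahler-Einstein
metrics of Kobayashi~\cite{Kob} and Tian-Yau~\cite{TY}, explicit metrics with
symmetry (see~\cite{Sz06} and Apostolov-Auvray-Sektnan~\cite{AAS}), and metrics
obtained from known ones by perturbation (see Sektnan~\cite{Sek}). In the
opposite direction Auvray~\cite{Auv13,Auv17} proved that a cscK metric of
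Poincar\'e type forces $D$ to have a cscK metric of strictly larger scalar
curvature, and Aoi~\cite{Aoi} approximated such a metric by cone metrics. We know
of no general existence criterion, and our purpose is to give one.

Let $X$ be a compact K\"ahler manifold of dimension $n\geq2$, let $\theta$ be a
K\"ahler form with class $\alpha$, and let $D$ be a smooth connected divisor.
Write $t=-\log|s_D|^2$, where $s_D$ is a defining section and the Hermitian
metric is scaled so that $t$ is large. A metric $\theta+dd^c\varphi$ on
$X\setminus D$ is of \emph{Poincar\'e type} if it is uniformly equivalent to the
complete metric $\theta-dd^c\log t$, if $\varphi=O(\log t)$, and if all covariant
derivatives of $\varphi$ of positive order are bounded. The average scalar
curvatures of $X\setminus D$ and of $D$ are
\[ \hat S=-n\frac{(K_X+D)\cdot\alpha^{n-1}}{\alpha^n},\qquad
\hat S_D=-(n-1)\frac{(K_X+D)\cdot D\cdot\alpha^{n-2}}{D\cdot\alpha^{n-1}}.\]
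We use uniform K-stability in the sense of
Boucksom-Hisamoto-Jonsson~\cite{BHJ17}. For the pair, $D$ has coefficient one.

\begin{thm}\label{thm:stable}
Let $\alpha=c_1(L)$ with $L$ ample. If $(X,D;L)$ and $(D,L|_D)$ are uniformly
K-stable, then $\alpha$ contains a cscK metric of Poincar\'e type on
$X\setminus D$.
\end{thm}

In Section~\ref{sec:stab} we deduce this from the following analytic result.
Here $\M$ and $\M^D$ are the Mabuchi functionals of the pair and of the divisor,
which we recall in Section~\ref{sec:prelim}.

\begin{thm}\label{thm:main}
Let $\alpha$ be any K\"ahler class and suppose that $\M$ and $\M^D$ are coercive.
Then $a=2/(\hat S_D-\hat S)$ is positive, and there is a cscK metric of
Poincar\'e type
\[ \theta+dd^c(u-a\log t) \]
with $u$ bounded. It is the limit, smoothly on compact subsets of $X\setminus D$,
of a sequence of cscK metrics with cone angles along $D$ tending to zero.
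\end{thm}

On surfaces this gives complete answers in classes far from the
K\"ahler-Einstein one.

\begin{cor}\label{cor:surf}
Let $n=2$ and let $K_X+D$ be ample. Suppose that no curve other than $D$ has
negative self-intersection. Then a K\"ahler class contains a cscK metric of
Poincar\'e type if and only if $\hat S<\hat S_D$.
\end{cor}

When $D$ has no holomorphic vector fields the hypothesis on $D$ in the two
theorems is necessary, by~\cite{Auv17} and Berman-Darvas-Lu~\cite{BDL20}. We do
not prove that the hypothesis on the pair is necessary. Nor do we treat
automorphisms, so the toric pieces themselves are not covered.

The difficulty is that the volume of a cusp decays exponentially with the
distance. A bound on the Mabuchi functional therefore says very little about
the metric far along the cusp, which is where the stability of $D$ has to be
used. On a polytope one would study the symplectic potential on the slice at
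distance $x$ from the face $D$. In Section~\ref{sec:cut} we replace these slices
by the restrictions to $D$ of envelopes with Lelong number $x$. Such envelopes
and their geodesic rays come from work of Ross-Witt Nystr\"om~\cite{RWN1,RWN2}
and Berman~\cite{Ber}.

In Section~\ref{sec:slices} we prove two inequalities for the slices of a cscK
cone metric. The first comes from cutting off a tip of the cusp, which lowers the
Mabuchi functional by at most a multiple of the volume removed. The second is a
sharp convexity inequality, and it takes the place of the toric formula
$\LL(f)=\int u^{ij}f_{ij}$ used in~\cite{Don02,Sz08}. The logarithmically
divergent terms in the two inequalities cancel, leaving a bound for the Mabuchi
functional of the slices. In Section~\ref{sec:est} we turn this into estimates
independent of the cone angle, adapting the methods of Chen-Cheng. For
K\"ahler-Einstein metrics the passage from cones to cusps is due to
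Guenancia~\cite{Gue}, and we use his model metrics.

\section{Preliminaries}\label{sec:prelim}

We normalise $dd^c$ so that $dd^ct=\kappa-[D]$, with $\kappa$ a smooth form in
$c_1(D)$. Put $\theta_x=\theta-x\kappa$ and $\alpha_x=[\theta_x]$ for
$0\leq x\leq2x_0$, where $x_0$ is small. Let
\[ V(x)=\frac{D\cdot\alpha_x^{n-1}}{(n-1)!},\qquad V=V(0),\qquad
c=\hat S_D-\hat S.\]

Let $\vartheta$ be $\theta_x$ or its restriction to $D$, and let $k$ be the
dimension. For a bounded $\vartheta$-psh function $u$ write
$\vartheta_u=\vartheta+dd^cu$, $\MA(u)=\vartheta_u^k/k!$, and
\[ E(u)=\frac1{(k+1)!}\sum_{j=0}^k\int u\,\vartheta_u^j\wedge\vartheta^{k-j},
\qquad J(u)=\int u\MA(0)-E(u).\]
It will always be clear from $u$ which $\vartheta$ is meant. We write $E^\chi$ and
$E^{\chi\chi}$ for the first and second derivatives of $E$ when $\vartheta$ is
moved in the direction of a smooth closed $(1,1)$-form $\chi$. If $u\leq0$ they
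are bounded by $C|E(u)|$, and if $\sup u=0$ then $|E(u)|=J(u)+O(1)$. We have
\begin{equation}\label{eq:euler}
(k+1)E(u)-E^\vartheta(u)=\int u\MA(u),
\end{equation}
and for continuous $u$ on $X$ the Poincar\'e-Lelong formula gives
\begin{equation}\label{eq:PL}
\int_Xt\MA(u)=\int_Xt\MA(0)+E^\kappa(u)-E(u|_D).
\end{equation}

We need two standard estimates (see~\cite{BBEGZ} and~\cite[Appendix]{BBJ}).
First, for each $p$ the integral of $e^{-p(u-\sup u)}$ against a smooth volume
form is bounded in terms of $J(u)$. We call this Skoda's estimate. Second, let
$I(u,v)=\int(u-v)(\MA(v)-\MA(u))$. There is $\gamma>0$ such that for potentials
of finite energy with $J(u_i)\leq B$,
\begin{equation}\label{eq:holder}
\Big|\int(u_1-u_2)(\MA(u_3)-\MA(u_4))\Big|\leq
C\,I(u_1,u_2)^\gamma I(u_3,u_4)^\gamma B^{1-2\gamma}.
\end{equation}
This also controls mixed measures, since they are dominated by the
Monge-Amp\`ere measure of an average. As $-\log t$ has finite energy, we get
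\begin{equation}\label{eq:logt}
\int_X\log t\,\MA(u)\leq C(1+J(u))^{1-\gamma}.
\end{equation}

Let $\nu=e^t\theta^n$. Near $D$ this is asymptotic to the product of $dt$, the
normalised measure on the circle, and a volume form $\nu_D$ on $D$. The form
$\eta=dd^c\log\nu$ extends smoothly to $X$ and represents $c_1(K_X+D)$, and
$\eta|_D=dd^c\log\nu_D$. For small $\beta\geq0$ put
$\nu_\beta=e^{-\beta t}\nu$ and $\eta_\beta=\eta-\beta\kappa$. Writing
$\Ent(m|\nu)=\int\log(m/\nu)\,dm$, we define on $\theta_x$-psh functions
\[ \begin{aligned}
\M_{\beta,x}(u)&=\Ent(\MA(u)|\nu_\beta)+E^{\eta_\beta}(u)+\hat S_{\beta,x}E(u)
&&\text{on }X,\\
\M^D_{\beta,x}(v)&=\Ent(\MA(v)|\nu_D)+E^{\eta_\beta}(v)+\hat S^D_{\beta,x}E(v)
&&\text{on }D.
\end{aligned}\]
The constants are chosen to make the functionals invariant under adding
constants to the potential, so that
\[ c_{\beta,x}:=\hat S^D_{\beta,x}-\hat S_{\beta,0}=c+O(x+\beta).\]
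We set $\M=\M_{0,0}$ and $\M^D=\M^D_{0,0}$. A functional is \emph{coercive} if it
is at least $\delta J-C$ on smooth K\"ahler potentials, for some $\delta>0$.
Entropy is superadditive in $m$. Since $t^{-2}\nu$ has finite mass, the negative
part of its integrand satisfies
\begin{equation}\label{eq:entneg}
\int\big(\log(m/\nu_\beta)\big)_-\,dm\leq C+2\int\log t\,dm.
\end{equation}

For $\beta>0$, Berman-Darvas-Lu~\cite{BDL17} show that $\M_{\beta,x}$ is lower
semicontinuous on potentials of finite energy and convex along weak geodesics.
They also show that each such potential is a limit of smooth ones along which
the functional converges, so lower bounds extend from smooth potentials to all
of them. This last statement holds on $D$ too.

If $1/\beta$ is an integer we view $X$ as an orbifold with angle $2\pi\beta$
along $D$. Then $\nu_\beta$ is a smooth orbifold volume form, and $\M_{\beta,x}$
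is the Mabuchi functional of the orbifold. We use the existence theorem of
Chen-Cheng~\cite{CC2} in this setting: \emph{if $\M_{\beta,x}$ is coercive, then
it is minimised by the potential of a smooth orbifold cscK metric.} Their proof
applies unchanged to orbifolds, and general cone angles are treated by
Zheng~\cite{Zhe}.

Constants $C$ will never depend on $\beta$, on $x$ or on the potential under
consideration, while constants $C'$ may do so.

\begin{lem}\label{lem:class}
Given $\delta>0$, the following holds if $x_0$ is small enough. If $\beta>0$,
$B\geq0$ and $\M_{\beta,0}\geq2\delta J-B$, then
$\M_{\beta,x}\geq\delta J-B-C$ for $x\leq2x_0$, and $\inf\M_{\beta,x}$ is
continuous in $x$. The same is true on $D$.
\end{lem}
\begin{proof}
Let $u$ be a smooth potential for $\theta_x$ with $\sup u=0$. Given $x'$, put
$h=|x-x'|$ and $A=1+Ch$, so that
$A^{-1}\theta_x\leq\theta_{x'}\leq A\theta_x$. Let $u'$ be the largest
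$\theta_{x'}$-psh function below $Au$. Its Monge-Amp\`ere measure is carried by
$\{u'=Au\}$, and $m=A^n\MA(u)-\MA(u')$ is a positive measure of mass $O(h)$. The
function $u/A\geq u'$ is also $\theta_{x'}$-psh, and
\[ \int(u/A-u')\MA(u')\leq Ch(1+J(u)).\]
The left side bounds both $E(u/A)-E(u')$ and $I(u/A,u')$. By (\ref{eq:holder})
the values of $E$, $E^{\eta_\beta}$ and $J$ at $u$ and at $u'$ therefore differ
by at most $Ch^\gamma(1+J(u))$. Superadditivity of the entropy gives
\[ \M_{\beta,x'}(u')\leq A^n\M_{\beta,x}(u)+Ch^\gamma(1+J(u))
-\Ent(m|\nu_\beta).\]
By (\ref{eq:logt}) and (\ref{eq:entneg}) the last term is at most
$C(1+J(u))^{1-\gamma}$, and taking $x'=0$ proves the first claim. For fixed
$\beta$ the measure $\nu_\beta$ is finite, so by Jensen's inequality the last
term is at most $C'h\log(1/h)$. Taking $u$ nearly minimising proves continuity.
The argument on $D$ is the same.
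\end{proof}

\section{Cutting off the cusp}\label{sec:cut}

In this section $\beta>0$, and $\varphi$ is any continuous $\theta$-psh function,
smooth outside $D$, such that $\mu=\MA(\varphi)$ has finite entropy with respect
to $\nu_\beta$. We will split its Mabuchi functional into a part on $X$ and an
integral of Mabuchi functionals on $D$. The result is
Proposition~\ref{prop:cut}.

For $0\leq x\leq2x_0$ let $\psi_x$ be the largest $\theta_x$-psh function below
$\varphi+xt$, and put
\[ v_x=\psi_x|_D,\qquad K_x=\{\psi_x=\varphi+xt\},\qquad
\Omega_x=X\setminus K_x.\]
We call the $v_x$ the \emph{slices} of $\varphi$. We normalise $\sup\varphi$ to be
a fixed negative constant for which all the $\psi_x$ are non-positive.

For $x>0$ we can replace the obstacle by a smooth function without changing
$\psi_x$. By Berman~\cite{Ber} the forms $dd^c\psi_x$ are then bounded, locally
uniformly in $x>0$, and
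\[ \MA(\psi_x)=1_{K_x}\mu,\qquad\text{so}\qquad
\mu(\Omega_\epsilon)=\int_0^\epsilon V(x)\,dx.\]
The function $\psi_x(z)$ is concave in $x$, and the sets $\Omega_x$ increase. It
is also jointly continuous. For $x>0$ this follows by comparing $\psi_{x'}$ with
multiples of $\psi_x$. At $x=0$ it follows from
$\varphi-C'x\leq\psi_x\leq\varphi+xt$ and Hartogs' lemma.

More generally, call a family $(\psi_x)_{0\leq x\leq\epsilon}$ of $\theta_x$-psh
functions \emph{admissible} if it is jointly continuous and concave in $x$. It
defines a subgeodesic of continuous $\theta$-psh functions
\begin{equation}\label{eq:ray}
\varphi_s=\max_{0\leq x\leq\epsilon}\big(\psi_x-x(t-s)\big),\qquad s\geq0.
\end{equation}
Dilate the directions normal to $D$ by $e^{s/2}$ and put $\rho=t-s$. As
$s\to\infty$, the functions $\varphi_s$ converge locally uniformly on the
punctured normal bundle to $\max_x(v_x(y)-x\rho)$, where $y\in D$. Let $\mu^N$ be
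the Monge-Amp\`ere measure of this limit, thought of as a measure in $(y,\rho)$.

\begin{lem}\label{lem:limit}
For an admissible family there is a measure $\Pi$ in the variables $(y,x,\rho)$,
carried by $\{\rho\in\partial_xv_x(y)\}$, whose marginals are $\MA(v_x)\,dx$ and
$\mu^N$. Moreover
\[ \lim_{s\to\infty}\Big(E(\varphi_s)-s\int_0^\epsilon\frac{\alpha_x^n}{n!}dx\Big)
=E(\psi_\epsilon)+\int_0^\epsilon E(v_x)\,dx
-\int_0^\epsilon\!\!\int_Xt\,\frac{\theta_x^n}{n!}\,dx.\]
The formula obtained by differentiating with respect to $\theta$ holds for
$E^\chi$.
\end{lem}
\begin{proof}
Suppose first that the family is strictly concave, so that the maximum is
attained at a unique point $x(y,\rho)$, which is continuous. If $v$ is smooth with
$\partial_x^2v<0$, the limiting potential is $C^{1,1}$. Its form is
$\theta_x+dd^cv_x+|\partial_x^2v|\,dx\wedge d^cx$ where $0<x<\epsilon$, and is
pulled back from $D$ elsewhere. Hence the map $(y,x)$ pushes $\mu^N$ forward to
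$\MA(v_x)\,dx$. This statement is local on $D$ and passes to uniform limits, so by
mollification it holds for all strictly concave families. In general we apply it
to $\psi_x-hx^2$ and let $h\to0$. The resulting measures $\Pi$ are tight, because
$\partial_xv$ is bounded when $x$ is in a compact subset of $(0,\epsilon)$.

On compact subsets of $X\setminus D$ we have
$\varphi_s-\epsilon s\to\psi_\epsilon-\epsilon t$, so
$\MA(\varphi_s)\to\MA(\psi_\epsilon)$. The masses of $\MA(\psi_\epsilon)$ and
$\mu^N$ add up to $\alpha^n/n!$, so no mass is lost in the limit. Now join two
strictly concave families by a segment, with direction $f_x$. The derivative of
$E(\varphi_s)$ along it is the integral against $\MA(\varphi_s)$ of $f$,
evaluated at the maximising $x$. This converges boundedly to
\[ \int_Xf_\epsilon\MA(\psi_\epsilon)+\int_0^\epsilon\!\!\int_Df_x\MA(v_x)\,dx,\]
which is the derivative of the right side of our formula. So the formula holds
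for differences of strictly concave families, and by uniform approximation for
differences of any two. For the zero family it follows from
$E(\epsilon(s-t)_+)=\int_0^\epsilon\int_X(s-t)_+\theta_x^n/n!\,dx$.

Finally we may replace $\theta$ by $\theta+r\chi$, with $\chi$ K\"ahler and
$r\geq0$. All the terms are polynomials in $r$ of bounded degree, so their
coefficients converge.
\end{proof}

We return to the envelopes and take $0<\epsilon\leq x_0$. Now (\ref{eq:ray}) is a
weak geodesic ray starting at $\varphi$ (see~\cite{RWN1}). Indeed, by Kiselman's
minimum principle it is the largest subgeodesic with this initial value and
growth. It is the ray of the deformation to the normal cone of $D$. Along it $E$
is linear, and $E^\chi$ is convex for $\chi\geq0$. Setting
\[ e(x)=-E(v_x)\geq0,\]
we obtain from the lemma
\begin{align}
E(\varphi)&=E(\psi_\epsilon)-\int_0^\epsilon e\,dx+O(\epsilon),\label{eq:E}\\
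E^\chi(\varphi)&=E^\chi(\psi_\epsilon)+\int_0^\epsilon E^\chi(v_x)\,dx
+R_\epsilon(\chi)+O(\epsilon).\label{eq:Echi}
\end{align}
Here $R_\epsilon$ is linear in $\chi$ and non-negative when $\chi\geq0$, so
$|R_\epsilon(\eta_\beta)|\leq CR_\epsilon(\theta)$.

The Futaki invariant of this degeneration is
\[ \LL_\beta(\epsilon)=\int_0^\epsilon
\big(\beta+(\epsilon-x)c_{\beta,x}\big)V(x)\,dx.\]

\begin{lem}\label{lem:slope}
We have
$\M_{\beta,0}(\varphi_s)\leq\M_{\beta,0}(\varphi)+s\LL_\beta(\epsilon)$. Also, if
$\M_{\beta,0}-\delta J$ is bounded below for each small $\beta>0$, then
$c\geq\delta$.
\end{lem}
\begin{proof}
The smooth potential $\tilde\varphi_s=\epsilon\log(1+e^{s-t})$ stays within $C'$
of $\varphi_s$, and direct computation gives $\MA(\tilde\varphi_s)\leq C\nu$. By
(\ref{eq:PL}) and Lemma~\ref{lem:limit} its entropy is at most
$\beta s\int_0^\epsilon V(x)\,dx+C'$. The remaining terms of $\M_{\beta,0}$ have
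slope
\[ \int_0^\epsilon\Big(\frac{\eta_\beta\cdot\alpha_x^{n-1}}{(n-1)!}
+\hat S_{\beta,0}\frac{\alpha_x^n}{n!}\Big)dx.\]
This integrand vanishes at $x=0$ and has derivative $c_{\beta,x}V(x)$. Thus
$\M_{\beta,0}(\tilde\varphi_S)\leq S\LL_\beta(\epsilon)+C'$. At time $s$, the
geodesic from $\varphi$ to $\tilde\varphi_S$ is within $C's/S$ of $\varphi_s$.
Letting $S\to\infty$, the first claim follows from convexity and lower
semicontinuity.

The slope of $J(\tilde\varphi_s)$ is $\int_0^\epsilon(\epsilon-x)V(x)\,dx$. The
second claim follows by letting $\beta\to0$ and then $\epsilon\to0$.
\end{proof}

The slices need not be twice differentiable in $x$, so we work with
\[ Q_h(\cdot,x)=h^{-2}(2\psi_x-\psi_{x+h}-\psi_{x-h})\geq0.\]
To allow for the variation of the K\"ahler class on $D$, we correct $e$ to
\[ \tilde e(x)=e(x)-\int_0^x\big(2E^\kappa(v_r)+(x-r)E^{\kappa\kappa}(v_r)\big)dr.\]
Note that $|\tilde e-e|(x)\leq C\int_0^xe$.

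\begin{lem}\label{lem:second}
For smooth $w\geq0$ with compact support in $(0,x_0)$,
\[ \limsup_{h\to0}\int w(x)\int_DQ_h\MA(v_x)\,dx\leq\int w''\tilde e\,dx.\]
In particular $\tilde e$ is convex.
\end{lem}
\begin{proof}
Let $v(r)$, for $|r|\leq h$, be the affine path from $v_{x-h}$ to $v_{x+h}$. Then
$v(r)$ is $\theta_{x+r}$-psh. Let $f,f_1,f_2$ be the values of
$E,E^\kappa,E^{\kappa\kappa}$ on it. Differentiating, we find
\[ f''+2f_1'+f_2=-\int_Dd\dot v\wedge d^c\dot v\wedge
\frac{(\theta_{x+r}+dd^cv(r))^{n-2}}{(n-2)!}\leq0.\]
Concavity of $E$ gives $h^2\int_DQ_h\MA(v_x)\leq2E(v_x)-2f(0)$. Integrating the
previous inequality against $h-|r|$, we see that this is at most
\[ e(x+h)+e(x-h)-2e(x)-\int_{-h}^h
\big(2\operatorname{sgn}(r)f_1+(h-|r|)f_2\big)dr.\]
If $f_1,f_2$ were evaluated at $v_{x+r}$ in place of $v(r)$, this would be the
second difference of $\tilde e$. We have $0\leq v_{x+r}-v(r)\leq h^2Q_h$, and all
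the forms are bounded, so the error is at most $C'h^3\int_DQ_h\,\theta^{n-1}$.
Since $\int wQ_h\,dx$ is bounded, the error disappears when we divide by $h^2$,
integrate against $w$ and let $h\to0$.
\end{proof}

\begin{prop}\label{prop:cut}
Let $w=\varsigma x^2(1-x/\epsilon)^2$ with $\varsigma>0$. Then
\[ \begin{aligned}
\M_{\beta,0}(\varphi)-\M_{\beta,\epsilon}(\psi_\epsilon)\geq{}&
\int_0^\epsilon\Big(\M^D_{\beta,x}(v_x)+c_{\beta,x}e+V(x)\log w
-4w''\tilde e\Big)dx\\
&+\beta\int\rho\,d\Pi-C\epsilon|E(\varphi)|.
\end{aligned}\]
\end{prop}
\begin{proof}
For $x\leq x_0$ we have $\partial_x\psi_x\geq-C'$. So for large $s$ the measure
$\MA(\varphi_s)$ is the sum of $1_{K_\epsilon}\mu$ and a measure on
$\{\rho\geq-C'\}$ which converges to $\mu^N$. On this last set
$e^{\beta s}\nu_\beta$ converges to the finite measure
$\nu^N=e^{-\beta\rho}d\rho\,\nu_D$. Let $s\to\infty$ in Lemma~\ref{lem:slope}, and
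use Lemma~\ref{lem:limit} and the lower semicontinuity of entropy. We get
\[ \begin{aligned}
\M_{\beta,0}(\varphi)-\M_{\beta,\epsilon}(\psi_\epsilon)\geq{}&\Ent(\mu^N|\nu^N)\\
&+\int_0^\epsilon\big(E^{\eta_\beta}+\hat S_{\beta,0}E\big)(v_x)\,dx
-C\epsilon|E(\varphi)|.
\end{aligned}\]
The last term includes the effect of replacing $\hat S_{\beta,0}$ by
$\hat S_{\beta,\epsilon}$, which is controlled by (\ref{eq:E}).

It remains to estimate the entropy. Divide $[\epsilon',\epsilon-\epsilon']$ into
intervals $I$ of length $h$, and use $\Pi$ to split $\mu^N$ accordingly. The two
leftover end pieces have entropy at least $o(1)$ as $\epsilon'\to0$, by Jensen's
inequality. The piece belonging to $I$ projects to $m_I=\int_I\MA(v_x)\,dx$ on
$D$. Over each $y$ it lies in a $\rho$-interval of length at most
$4hQ_{2h}(y,x)$, for any $x\in I$. By Jensen's inequality in $\rho$, its entropy
with respect to $d\rho\,\nu_D$ is at least
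\[ h\Ent(m_I/h\,|\nu_D)-\int_I\int_D\log(4Q_{2h})\MA(v_x)\,dx.\]
Use $-\log(4Q_{2h})\geq\log w-4wQ_{2h}$ and sum over $I$. Then let $h\to0$, and
finally $\epsilon'\to0$. Lower semicontinuity, Fatou's lemma and
Lemma~\ref{lem:second} give
\[ \Ent(\mu^N|\nu^N)\geq\int_0^\epsilon\big(\Ent(\MA(v_x)|\nu_D)+V(x)\log w\big)dx
-4\int_0^\epsilon w\,\tilde e''+\beta\int\rho\,d\Pi.\]
Since $w$ vanishes to second order at both ends, we can integrate by parts.
\end{proof}

\section{The slices of a cscK metric}\label{sec:slices}

In this section and the next we assume that $\M$ and $\M^D$ are coercive. Since
$\M_{\beta,0}\geq\M-C\beta(1+J)$, and likewise on $D$, Lemma~\ref{lem:class} shows
that $\M_{\beta,x}$ and $\M^D_{\beta,x}$ are at least $\delta J-C$, uniformly for
small $\beta$ and $x\leq2x_0$. By Lemma~\ref{lem:slope} we have $c>0$. We put
$a=2/c$, and shrink $x_0$ so that $c_{\beta,x}\geq3c/4$.

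Let $1/\beta$ be a large integer and let $\varphi$ be the minimiser of
$\M_{\beta,0}$, normalised as before. Comparing with the zero potential shows
that $|E(\varphi)|\leq C$. By (\ref{eq:E}),
\begin{equation}\label{eq:global}
|E(\psi_x)|+\int_0^{x_0}e\,dx+|\tilde e(x)-e(x)|\leq C\qquad\text{for }x\leq x_0.
\end{equation}
The next result says that the slices stay bounded once we subtract
$a\log(x+\beta)$.

\begin{thm}\label{thm:slices}
For $\beta\leq\epsilon\leq x_0/2$ we have
\[ \int_0^\epsilon\Big(J(v_x)+\big|e(x)+aV\log(x+\beta)\big|\Big)dx\leq C\epsilon.\]
For $\beta/2\leq x\leq x_0/4$ we have $|e(x)+aV\log x|\leq C$.
\end{thm}

We will deduce this from the two inequalities described in the introduction.

\begin{prop}\label{prop:lip}
We have $\M_{\beta,0}(\varphi)-\M_{\beta,\epsilon}(\psi_\epsilon)\leq C\epsilon$.
\end{prop}
\begin{proof}
It is enough to show that $\inf\M_{\beta,x}$ is Lipschitz in $x$, uniformly in
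$\beta$. For this proof let $\varphi$ be the minimiser in the class $\alpha_x$,
with $\sup\varphi=0$. It remains an orbifold K\"ahler potential for
$\theta_{x+h}$ when $h$ is small. The infimum is continuous in $x$, so we only
need to bound the derivative of $\M_{\beta,x+h}(\varphi)$ at $h=0$. With
$G=\log(\mu/\nu_\beta)$ this derivative is
$-\int G\tr_\varphi\kappa\,d\mu+O(1)$.

The entropy $\int G\,d\mu$ is bounded above, so (\ref{eq:logt}) and
(\ref{eq:entneg}) give
\begin{equation}\label{eq:G}
\int|G|\,d\mu\leq C.
\end{equation}
The cscK equation reads
$\Delta_\varphi G+\tr_\varphi\eta_\beta+\hat S_{\beta,x}=0$. So for a large
constant $\Lambda$ both functions $f=\pm G-\Lambda\varphi$ satisfy
$\Delta_\varphi f\geq\tr_\varphi\theta-C$. Multiplying by $f_+$ and integrating,
we get $\int f_+\tr_\varphi\theta\,d\mu\leq C\int f_+\,d\mu\leq C$. Hence
$\int|G|\tr_\varphi\theta\,d\mu\leq C$, which bounds the derivative.
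\end{proof}

\begin{prop}\label{prop:convex}
On $(0,x_0)$ we have $\tilde e''\geq V(x)^2/\LL_\beta(x)$ as measures.
\end{prop}
\begin{proof}
For $z\notin D$ let $\xi_s(z)\in[0,x_0]$ maximise $\psi_x(z)-x(t(z)-s)$. It
increases with $s$, and its one-sided limits $\xi_{s-}\leq\xi_{s+}$ are the
smallest and largest maximisers. Note that $\xi_{0+}<\epsilon$ exactly on
$\Omega_\epsilon$, so on $(0,x_0)$ the law of $\xi_{0+}$ under $\mu$ is
$V(x)\,dx$.

We first show that the Futaki invariant limits how fast $\xi_s$ can move. Let
$\varphi_s$ be the ray with parameter $\epsilon$, and put $\mu_s=\MA(\varphi_s)$,
$f=\varphi_s-\varphi$ and $\vartheta_r=\theta_\varphi+r\,dd^cf$. Then
$\M_{\beta,0}(\varphi_s)-\M_{\beta,0}(\varphi)$ equals
\[ \Ent(\mu_s|\mu)+\int_0^1\!\!\int_Xf\Big((\eta_\beta+dd^cG)\wedge
\frac{\vartheta_r^{n-1}}{(n-1)!}+\hat S_{\beta,0}\frac{\vartheta_r^n}{n!}\Big)dr.\]
The bracket vanishes at $r=0$ by the cscK equation, and $\eta_\beta+dd^cG$ is
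bounded by $C'\theta_\varphi$. Integrating by parts, we see that the double
integral is bounded by $C'I(\varphi_s,\varphi)$. Since $|f|\leq s$, Pinsker's
inequality bounds this by $C's\Ent(\mu_s|\mu)^{1/2}$. Lemma~\ref{lem:slope} now
gives
\[ \Ent(\mu_s|\mu)\leq s\LL_\beta(\epsilon)+C's^{3/2}\]
for $s\leq1$, uniformly in $\epsilon$. In particular $\mu_s\to\mu$ in total
variation as $s\to0$.

The set $\{\xi_{0+}<\epsilon<\xi_{s-}\}$ is open and lies in $\Omega_\epsilon$. On
it $\varphi_s=\psi_\epsilon-\epsilon(t-s)$, so $\mu_s$ vanishes there. Writing the
entropy as $\int(g\log g-g+1)\,d\mu$ with $g=\mu_s/\mu$, we conclude that
\begin{equation}\label{eq:neck}
\mu\{\xi_{0+}<\epsilon<\xi_{s-}\}\leq s\LL_\beta(\epsilon)+C's^{3/2}.
\end{equation}

Next we transport second derivatives in $x$ from $X$ to $D$. From now on
$\varphi_s$ is the ray with parameter $x_0$. Let $w$ be as in
Lemma~\ref{lem:second}. For small $h$ and then small $r>0$, the function
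$\psi'_x=\psi_x-rw(x)Q_h$ is $\theta_x$-psh, being a convex combination of
$\psi_x$ and $(\psi_{x+h}+\psi_{x-h})/2$. Define $\varphi'_s$ from it by
(\ref{eq:ray}). The concave envelope of $\psi'$ in $x$ defines the same
$\varphi'_s$. It lies between $\psi'$ and $\psi$, and it is admissible by
Kiselman's minimum principle.

The function $E(\varphi_s)-E(\varphi'_s)$ is concave and bounded in $s$, hence
non-decreasing. Concavity of $E$ and Lemma~\ref{lem:limit} therefore give
\[ \int(\varphi_s-\varphi'_s)\,d\mu_s\leq E(\varphi_s)-E(\varphi'_s)
\leq\int_0^{x_0}\big(E(v_x)-E(\psi'_x|_D)\big)dx.\]
For almost every $(s,z)$ the derivative $\dot\xi_s(z)\geq0$ exists. At such a
point, if $0<\xi_s<x_0$, then $Q_h(z,\xi_s)\to1/\dot\xi_s\in(0,\infty]$ by
Legendre duality. Divide the inequality by $r$, let $r\to0$ and then let $h\to0$.
Since $\mu_s$ is absolutely continuous, Fatou's lemma and Lemma~\ref{lem:second}
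give
\[ \int\frac{w(\xi_s)}{\dot\xi_s}\,d\mu_s\leq\int w''\tilde e\,dx
\qquad\text{for almost every }s.\]

Finally put $\lambda(x)=V(x)/\LL_\beta(x)$, and use
$1/\dot\xi\geq(2\lambda-\lambda^2\dot\xi)_+$ with $\lambda$ evaluated at $\xi_s$.
The new integrand is bounded, so we can replace $\mu_s$ by $\mu$ with an error
tending to zero with $s$. Averaging over $0<s<S$ we obtain
\[ \begin{aligned}
\int w''\tilde e\,dx\geq{}&\int2w\lambda\,V(x)\,dx\\
&-\frac1S\int w\lambda^2\,\mu\{\xi_{0+}<x<\xi_{S-}\}\,dx-o(1)
\end{aligned}\]
as $S\to0$. By (\ref{eq:neck}) the right side is at least
$\int w\,V(x)^2/\LL_\beta\,dx-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slices}]
We have $\LL_\beta(x)=V(\beta x+x^2/a)(1+O(x))$. The function
\[ U(x)=\beta^{-1}\big(x\log x-(x+a\beta)\log(x+a\beta)\big)\]
satisfies $U''=(\beta x+x^2/a)^{-1}$ and $U=-a\log(x+\beta)+O(1)$. By
Proposition~\ref{prop:convex}, $\tilde e-VU+Cx\log x$ is convex. By
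(\ref{eq:global}) it is bounded in $L^1(0,x_0)$, so it is bounded below. Adding a
constant, we obtain a convex function $q\geq0$ with
\[ e=q-aV\log(x+\beta)+O(1),\qquad \tilde e''\leq q''+aV/x^2.\]

We now combine Propositions~\ref{prop:cut} and~\ref{prop:lip}. First,
\[ \int_0^\epsilon w''\tilde e\,dx\leq
C\varsigma\Big(\epsilon+\int_0^\epsilon q\,dx\Big).\]
Next choose $x_1\in[3x_0/4,x_0]$ with $e(x_1)\leq C$. By concavity
$\rho\geq Cv_{x_1}$ on the support of $\Pi$. Since $v_{x_1}/2$ is $\theta_x$-psh
with bounded energy, (\ref{eq:holder}) gives
\[ \int\rho\,d\Pi\geq-C\int_0^\epsilon(1+J(v_x))\,dx.\]
Lastly $c_{\beta,x}aV=2V(x)+O(x+\beta)$. So the logarithmic terms in
$c_{\beta,x}e$ and in $V(x)\log w$ combine to give $2V(x)\log(x/(x+\beta))$, whose
integral is at least $-C\epsilon$ when $\epsilon\geq\beta$. Using the coercivity
on $D$, we are left with
\[ \int_0^\epsilon\Big((\delta-C\beta)J(v_x)+(3c/4-C\varsigma)q\Big)dx
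\leq C(1+|\log\varsigma|)\,\epsilon.\]
Fixing a small $\varsigma$ proves the first statement. The second follows because
$q(x)$ is at most the mean of $q$ over $[0,2x]$.
\end{proof}

\section{Uniform estimates}\label{sec:est}

We now prove Theorem~\ref{thm:main}. Our reference metrics are
\[ \omega=\theta-a\,dd^c\tau,\qquad \tau=\log\frac{1-e^{-\beta t}}\beta.\]
Here $e^\tau$ is comparable to $\min(t,1/\beta)$, and $\omega^n$ is comparable to
$e^{-2\tau}\nu_\beta$.

Take local coordinates $(y,z)$ with $D=\{z=0\}$, and let $\zeta=z^\beta$ be the
orbifold coordinate. Then $\tau$ differs from $\log((1-|\zeta|^2)/\beta)$ by a
function which is bounded with all its derivatives, with respect to the product
of the flat metric in $y$ and the hyperbolic metric in $\zeta$. So every point is
the centre of a \emph{chart}, by which we mean a ball of fixed size in the local
cover, on which $\omega$ has bounded geometry uniformly in $\beta$
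(compare~\cite{Gue}). The derivatives of $\tau$ are bounded in the charts, and a
chart covers $X$ with multiplicity comparable to $e^\tau$. Since $D$ is connected,
the sets $\{|\tau-\tau_0|\leq C\}$ have bounded diameter.

Write
\[ u=\varphi+a\tau,\qquad\theta_\varphi^n=(\omega+dd^cu)^n=e^F\omega^n.\]
Then $F=G+2\tau+O(1)$, and the cscK equation gives
\begin{equation}\label{eq:F}
|\Delta_\varphi F|\leq C(1+\tr_\varphi\omega).
\end{equation}

\begin{thm}\label{thm:C0}
For small $\beta$ we have $|u|+|F|\leq C$.
\end{thm}

We begin by carrying Theorem~\ref{thm:slices} from $D$ back to $X$.

\begin{lem}\label{lem:OT}
For each $p\geq1$ and all sufficiently small $\beta$ we have
\[ \int_{\{t\geq T\}}e^{-pu}\omega^n\leq C_p/T\qquad\text{for }1\leq T\leq1/\beta.\]
In particular the integral of $e^{-pu}$ over any chart is at most $C_p$.
\end{lem}
\begin{proof}
Where $t$ is bounded we can use Skoda's estimate for $\varphi$, so let $T$ be
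large. By Theorem~\ref{thm:slices} there is $x\in[1/(4pT),1/(2pT)]$ with
$J(v_x)\leq C_p$ and $\sup v_x\geq-a\log T-C_p$. Let $\Phi=p(\psi_x+a\log T)$.
Skoda's estimate on $D$ gives $\int_De^{-\Phi}\nu_D\leq C_p$.

On a polydisc with coordinates $(y,z)$, the function $\Phi$ is psh after adding a
bounded function. Let $k=\lceil2T\rceil$. We apply the Ohsawa-Takegoshi
theorem~\cite{OT} on the cover $z\mapsto z^k$, and average over the deck group.
This gives a holomorphic $f$, equal to $1$ on $D$, with
\[ \frac1k\int|f|^2e^{-\Phi}|z|^{2/k-2}\leq C_p.\]
Since $\Phi\leq pa\log T$, on a smaller polydisc $|f|$ is bounded by a power of
$T$. On $\{t\geq T\}$ we have $|z|\leq Ce^{-T/2}$, so $|f|\geq1/2$ there. On the
same set, $\varphi\geq\psi_x-xt$ gives $pu\geq\Phi-t/(2T)-C_p$. Hence
\[ \int_{\{t\geq T\}}e^{-pu}e^{-t/T}\,d\nu\leq C_pT.\]
Now $\omega^n\leq CT^{-2}e^{-t/T}\nu$ on $\{T\leq t\leq2T\}$, and on all of
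$\{t\geq T\}$ if $T=1/\beta$. Summing over dyadic $T$ finishes the proof.
\end{proof}

\begin{lem}\label{lem:tip}
Let $\beta\leq\epsilon\leq x_0/4$ and $\sigma=\tau+\log\epsilon$. Then
\[ \int_{\Omega_\epsilon}\big(|F|+|u|+|\sigma|\big)\,d\mu\leq C\epsilon.\]
\end{lem}
\begin{proof}
Applying (\ref{eq:PL}) to $\psi_x$ gives
\begin{equation}\label{eq:tK}
\int_{K_x}t\,d\mu=e(x)+O(1).
\end{equation}
So for $x=2^{-j}\epsilon\geq\beta/2$ with $j\geq1$, the integral of $t$ over
$\Omega_{2x}\setminus\Omega_x$ is bounded. We have $\sigma_+\leq j+xt$, so the
integral of $\sigma_+$ over this set is at most $Cj2^{-j}\epsilon$. The remaining
set has mass $O(\beta)$, and $\sigma\leq\log(\epsilon/\beta)$ everywhere. Thus
$\int_{\Omega_\epsilon}\sigma_+\,d\mu\leq C\epsilon$.

Put $\ell=aV\epsilon\log\epsilon$. By Theorem~\ref{thm:slices}, up to errors
$O(\epsilon)$ we have $\epsilon e(\epsilon)=-\ell$, and the integrals over
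$[0,\epsilon]$ of $E(v_x)$, $E^\theta(v_x)$ and $E^{\eta_\beta}(v_x)$ are $\ell$,
$(n-1)\ell$ and $-\hat S_D\ell$. Apply (\ref{eq:euler}) to $\varphi$ and to
$\psi_\epsilon$, and subtract. Using (\ref{eq:E}) and (\ref{eq:tK}) we get
\[ E^\theta(\varphi)-E^\theta(\psi_\epsilon)=n\ell
-\int_{\Omega_\epsilon}\varphi\,d\mu+O(\epsilon).\]
Comparing with (\ref{eq:Echi}), this says that
\begin{equation}\label{eq:R}
0\leq R_\epsilon(\theta)=\int_{\Omega_\epsilon}(a\sigma-u)\,d\mu+O(\epsilon).
\end{equation}
By (\ref{eq:E}) and (\ref{eq:Echi}), Proposition~\ref{prop:lip} becomes
$\int_{\Omega_\epsilon}G\,d\mu+R_\epsilon(\eta_\beta)-c\ell\leq C\epsilon$. Since
$ca=2$ and $G-2\log\epsilon=F-2\sigma+O(1)$, we deduce
\[ \int_{\Omega_\epsilon}(F+2\sigma_-)\,d\mu\leq C\epsilon
+C_1\int_{\Omega_\epsilon}u_-\,d\mu.\]

Let $p=C_1+1$ and $f=F+\frac32\sigma_--pu_-$. The last inequality says that
$\int_{\Omega_\epsilon}(f+\frac12\sigma_-+u_-)\,d\mu\leq C\epsilon$. On the other
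hand $f_-e^f\leq1$, so Lemma~\ref{lem:OT} gives
\[ \int_Xf_-\,d\mu\leq\int_Xe^{pu_--\frac32\sigma_-}\omega^n\leq C\epsilon.\]
Therefore $|f|$, $\sigma_-$ and $u_-$ have integrals $O(\epsilon)$ over
$\Omega_\epsilon$, and so does $|F|$. The bound for $u_+$ follows from
(\ref{eq:R}).
\end{proof}

Let us write
\[ M=\max(1,\sup F),\qquad N=\max(1,-\inf u).\]

\begin{lem}\label{lem:local}
We have $u\leq C$, and $\int_{\{t\geq T\}}|F|\,d\mu\leq CN/T$ for
$1\leq T\leq1/\beta$.
\end{lem}
\begin{proof}
Let $u$ attain its maximum at $z_0$, and put
$\epsilon=\min(e^{-\tau(z_0)},x_0/4)$. By Lemma~\ref{lem:tip}, half of the mass of
$\Omega_\epsilon$ lies in a set $Y$ on which $|F|+|u|+|\sigma|\leq C$. This set
has $\omega$-volume at least $\epsilon/C$, and it lies within bounded distance of
$z_0$. The function $u(z_0)-u\geq0$ vanishes at $z_0$ and its $\omega$-Laplacian
is at most $n$. The weak Harnack inequality along a bounded chain of charts gives
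$\int_Y(u(z_0)-u)\,\omega^n\leq C\epsilon$. Hence $u(z_0)\leq C$.

For $\beta\leq x\leq x_0/4$ it follows that $\psi_x\leq a\log x+C$ where
$t=1/x+O(1)$. By the maximum principle on discs transverse to $D$, the same holds
on $\{t\geq1/x\}$. At a point of $K_x$ in this set we get
$xt-a\log(xt)\leq N+C$, and so $xt<C_2N$ for a constant $C_2\geq1$. Thus
$\{t\geq T\}\subset\Omega_x$ for $x=C_2N/T$, and Lemma~\ref{lem:tip} gives the
second claim. If this $x$ exceeds $x_0/4$ we use $\int_X|F|\,d\mu\leq C$ instead,
which follows from (\ref{eq:logt}) and (\ref{eq:G}).
\end{proof}

We will use the following consequence of the Alexandrov-Bakelman-Pucci estimate,
in the manner of B\l ocki~\cite{Blo}. Suppose that $\omega'\geq\omega/2$, that
$\omega'+dd^cf>0$, and that $(\omega'+dd^cf)^n\leq e^B\omega^n$. Then in a chart
centred at a minimum point of $f$,
\begin{equation}\label{eq:ABP}
\operatorname{Vol}\{f\leq\inf f+C\}\geq e^{-2B}/C.
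\end{equation}
To see this, add a small multiple of the squared distance from the centre to $f$.
On the contact set, its real Hessian determinant is at most $Ce^{2B}$. Applying
(\ref{eq:ABP}) to $u$ and using Lemma~\ref{lem:OT}, we get
\begin{equation}\label{eq:NM}
N\leq2M/p+C_p.
\end{equation}
So it will be enough to bound $M$ linearly in terms of $N$. This needs an
auxiliary Monge-Amp\`ere equation, as in~\cite{CC1}, and we must control its
solution along the whole cusp.

\begin{lem}\label{lem:shell}
There is $p_0>0$ such that for every $\theta$-psh function $\Psi$ and all large
$T$,
\[ \int_{\{T\leq t\leq T+1\}}e^{-p_0(\Psi-S(T))}\,d\nu\leq C,\qquad
\text{where }S(T)=\sup_{\{t\geq T\}}\Psi.\]
\end{lem}
\begin{proof}
Cover $D$ by finitely many polydiscs, and on each one add a local potential of
$\theta$ to $\Psi$. The supremum over $\{\log|z|^2\leq-r\}$ is a convex decreasing
function of $r$. By compactness of normalised $\theta$-psh functions it drops by
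at most $C$ on the first unit interval, and hence on every later one. Therefore
$S(T-2)\leq S(T)+C$.

After dilating $z$ by $e^{T/2}$, the connected set $\{t\geq T\}$ is covered by a
bounded number of balls of fixed size, whose doubles lie in $\{t>T-2\}$. The
function $\Psi-S(T)$ is at most $C$ on the doubles and is zero at some point of
$\{t\geq T\}$. H\"ormander's local integrability estimate for psh functions,
applied along chains of these balls, gives the result.
\end{proof}

\begin{lem}\label{lem:barrier}
There are constants $\varsigma_0,C_3>0$ with the following property. Let
$A\geq1$, and let $0\leq m'\leq A\mu$ be a smooth orbifold measure with
$m'\{t\geq T\}\leq\varsigma_0/T$ for $1\leq T\leq1/\beta$. If $\beta$ is small in
terms of $A$, then there is a smooth orbifold function $b$ with
\[ |b|\leq C_3M+C_A,\qquad
\Delta_\varphi b\geq n(m'/\mu)^{1/n}-2\tr_\varphi\omega.\]
\end{lem}
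\begin{proof}
Only the constants written $C_A$ and $T_A$ will depend on $A$. Put
$\mu_0=\omega^n/n!$, and let $m$ be the sum of $m'$ and the multiple of $\mu_0$
which gives total mass $\mu_0(X)$. By Yau's theorem on the orbifold there is a
$\theta$-psh $\Psi$ with $\MA(\Psi)=m$ and $\sup\Psi=0$. Since
$m\leq A\mu+\mu_0$, (\ref{eq:holder}) gives
$J(\Psi)\leq C_A(1+J(\Psi))^{1-\gamma}$, and so $J(\Psi)\leq C_A$.

Fix a smooth concave function $\chi$, equal to $r$ for $r\leq1$, constant for
$r\geq2$, and with $\chi''<0$ in between. Let $\chi_T=T\chi(t/T)$, and define $g$
by
\[ Vg(\log T)=\int_X\chi_T\,d(\mu_0-m).\]
Both $g'(\log T)$ and $g''(\log T)$ are bounded by $CT|\mu_0-m|\{t\geq T\}$. For
$1\leq T\leq1/\beta$ this is $O(\varsigma_0)$. So if $\varsigma_0$ is small, then
$\omega'=\omega+dd^cg(\tau)$ lies between $\omega/2$ and $2\omega$. For
$T\geq1/\beta$ we have
$|\mu_0-m|\{t\geq T\}\leq C\beta\min(1,Ae^{M-\beta T})$, so $g$ varies by at most
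$CM+C_A$ in this range. Set
\[ b=\Psi+a\tau-g(\tau).\]
Then $\omega'+dd^cb=\theta_\Psi$, and the arithmetic-geometric mean inequality
gives the bound for $\Delta_\varphi b$.

To bound $b$, let
$\Theta=\frac1{n!}\sum_{j=0}^{n-1}\omega^j\wedge\theta_\Psi^{n-1-j}$ and consider
the positive measure $\lambda_T=-\chi_T''\,dt\wedge d^ct\wedge\Theta$ on
$\{T\leq t\leq2T\}$. Integration by parts gives
\[ Vg(\log T)=\int(\Psi+a\tau)\,(\lambda_T-\chi_T'\kappa\wedge\Theta),\qquad
\lambda_T(X)=\int\chi_T'\kappa\wedge\Theta.\]
The energy bound implies $\int(|\Psi|+\log t)\,\theta\wedge\Theta\leq C_A$. Since
$\int\kappa\wedge\Theta=V$, it follows that
$|\lambda_T(X)-V|\leq C_A/\log T$. As $|g(\tau)|\leq C\log T$ on the support of
$\lambda_T$, for $T\geq T_A$ we get
\begin{equation}\label{eq:mean}
V/2\leq\lambda_T(X)\leq2V,\qquad\Big|\int b\,d\lambda_T\Big|\leq CM+C_A.
\end{equation}

In particular $b\geq-CM-C_A$ somewhere in $\{T\leq t\leq2T\}$. The function
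$b-\Psi$ has bounded oscillation on this set. So by Lemma~\ref{lem:shell} the mean
of $e^{-p_0b}$ on $\{T\leq t\leq T+1\}$ is at most $e^{CM+C_A}$. On
$\{t\leq T_A\}$ we use Skoda's estimate. A bound of the same form therefore holds
on every chart, and (\ref{eq:ABP}) gives $b\geq-CM-C_A$.

For $T_A\leq T\leq1/\beta$ we have $\lambda_T\geq T\omega^n/C$ on
$\{5T/4\leq t\leq7T/4\}$. By (\ref{eq:mean}) and the lower bound, the mean of
$|b|$ there is at most $CM+C_A$. The sub-mean value inequality in charts now gives
$b\leq CM+C_A$ on $\{t=3T/2\}$. For smaller $t$ the upper bound follows from
$\Psi\leq0$. For larger $t$ it follows from the maximum principle for $\Psi$ on
transverse discs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C0}]
Let $m'=A\,f(F-k)\,\mu$, where $f$ is a smooth cutoff function vanishing on
$(-\infty,0]$ and equal to $1$ on $[1,\infty)$. By Lemma~\ref{lem:local} we can
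apply Lemma~\ref{lem:barrier} if $k=C_AN$ with $C_A$ large. By (\ref{eq:F}), for a
fixed large $\Lambda$ and any $0<\varsigma\leq1$,
\[ \Delta_\varphi(F-\Lambda u+\varsigma b)\geq\varsigma n(m'/\mu)^{1/n}-C.\]
Choose $\varsigma$ with $\varsigma C_3\leq1/4$, and then $A$ with
$\varsigma nA^{1/n}>C$. At a maximum point of $F-\Lambda u+\varsigma b$ we must
have $F\leq k+1$. Hence $M\leq CN+M/2$, that is, $M\leq CN$. Together with
(\ref{eq:NM}) for large $p$, this bounds both $M$ and $N$.

At a minimum point of $F+\Lambda u$, (\ref{eq:F}) gives $\tr_\varphi\omega\leq C$
and so $F\geq-C$. This bounds $F$ from below everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We add a weight to the integral estimate of~\cite{CC1}. Fix $p\geq2$ and a value
$\tau_0$ of $\tau$, and put
\[ \begin{gathered}
H=\tr_\omega\theta_\varphi,\qquad f=-\tfrac2p\sqrt{1+(\tau-\tau_0)^2},\\
Z=f-pF-\Lambda u,\qquad W=\log H-F+Z.
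\end{gathered}\]
The Aubin-Yau inequality says that
$\Delta_\varphi\log H\geq H^{-1}\Delta_\omega F-C\tr_\varphi\omega$. Since
$H\geq1/C$, this and (\ref{eq:F}) give, for $\Lambda$ large in terms of $p$,
\[ \Delta_\varphi W\geq-\frac{\Delta_\omega Z}{pH}+\tr_\varphi\omega-C_p.\]
Multiply by $e^{pW}$ and integrate against $\mu$. The left side becomes
$-p\int e^{pW}|\nabla W|^2_\varphi\,d\mu$. Since $e^{pW+F}/H=e^{(p-1)W+Z}$, the
first term on the right becomes
\[ \frac1p\int\frac{e^{pW}}H\big(|\nabla Z|_\omega^2
+(p-1)\langle\nabla W,\nabla Z\rangle_\omega\big)d\mu
\geq-\frac p4\int e^{pW}|\nabla W|_\varphi^2\,d\mu.\]
Hence $\int e^{pW}(\tr_\varphi\omega-C_p)\,d\mu\leq0$. As
$\tr_\varphi\omega\geq H^{1/(n-1)}/C$, it follows that
\[ \int e^{pf}H^p\,\omega^n\leq C_p\int e^{pf}\omega^n\leq C_pe^{-\tau_0}.\]
So $H$ and $\tr_\varphi\omega$ are bounded in $L^p$ on every chart, for every $p$.

The local estimate of Chen-Cheng~\cite{CC1} (Section 6 of the arXiv version)
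states that a cscK metric on a ball, for which these two traces are bounded in
$L^p$ with $p>3n(n-1)$, is uniformly equivalent to the flat metric on a smaller
ball, with bounds on all its derivatives. Thus
$\omega/C\leq\theta_\varphi\leq C\omega$, and all derivatives of $u$ are bounded
in charts, uniformly in $\beta$. As $\beta\to0$ we have $\tau\to\log t$ smoothly
on compact subsets of $X\setminus D$, and a subsequence of our metrics converges
to the required one.
\end{proof}

\section{K-stability}\label{sec:stab}

To prove Theorem~\ref{thm:stable} we have to pass from stability to coercivity.
For the pair, the usual compactness argument is not available because $\nu$ has
infinite mass. Cutting off the cusp lets us work at a positive cone angle
instead.

\begin{prop}\label{prop:angle}
Suppose that $\M^D$ is coercive, and that there is $\delta>0$ such that
$\M_{\beta,0}-2\delta J$ is bounded below for each small $\beta>0$. Then $\M$ is
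coercive.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:slope} we have $c\geq2\delta$. Fix $x_0$ so that
Lemma~\ref{lem:class} applies on $X$ and on $D$, and so that $c_{0,x}\geq3c/4$.
Let $\varphi$ be a smooth potential, normalised as in Section~\ref{sec:cut}, and
put $B=|E(\varphi)|$. In Proposition~\ref{prop:cut} let $\beta\to0$, recalling
that $\rho\geq-C'$. For a small fixed $\varsigma$ we get
\[ \M(\varphi)\geq\M_{0,\epsilon}(\psi_\epsilon)+\delta\int_0^\epsilon e\,dx
-C\epsilon B-C.\]
On $K_\epsilon$ we have $\epsilon t\leq-\varphi$, so
$\int t\MA(\psi_\epsilon)\leq CB/\epsilon$. For any small $\beta>0$ it follows
that
\[ \M_{0,\epsilon}(\psi_\epsilon)\geq\M_{\beta,\epsilon}(\psi_\epsilon)
-C\beta B/\epsilon\geq\delta J(\psi_\epsilon)-C\beta B/\epsilon-C_\beta.\]
The concave function $x\mapsto\int\psi_x\theta^n$ is at least $-C$ at $0$, and at
least $-CB$ at $x_0$. Hence
$J(\psi_\epsilon)\geq|E(\psi_\epsilon)|-C\epsilon B-C$. Combining these
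inequalities with (\ref{eq:E}), we find
\[ \M(\varphi)\geq(\delta-C\epsilon-C\beta/\epsilon)B-C_\beta.\]
Since $B\geq J(\varphi)$, it remains to choose first $\epsilon$ and then $\beta$
small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
By Trusiani~\cite{Tru} the divisor has a cscK metric, and $\M^D$ is coercive
by~\cite{BDL20}. We check the other hypothesis of Proposition~\ref{prop:angle} by
following Li's argument~\cite{Li}. In the notation of~\cite{BHJ17}, with the
functionals scaled as in Section~\ref{sec:prelim}, stability of the pair means
that for some $\delta>0$
\begin{equation}\label{eq:NA}
\int\big(A_X(v)-v(D)\big)\MA(\phi)+E^\eta(\phi)+\hat SE(\phi)\geq3\delta J(\phi)
\end{equation}
for the non-Archimedean metric $\phi$ of every ample test-configuration. Here
$A_X$ is the log discrepancy.

Trusiani proves that any $\phi$ of finite energy is a strong limit of
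test-configurations along which $\int A_X\MA$ converges. The function $v(D)$ is
lower semicontinuous and lies between $0$ and $A_X(v)$. So (\ref{eq:NA}) extends
to all $\phi$ of finite energy with $\int A_X\MA(\phi)<\infty$.

Suppose that $\M_{\beta,0}-2\delta J$ is not bounded below. Convexity and the
compactness of sets of bounded entropy~\cite{BBEGZ} then produce, as
in~\cite{BBJ}, a geodesic ray $u_s$ of finite energy with
\[ u_0=0,\qquad\sup u_s=0,\qquad E(u_s)=-s,\qquad
\M_{\beta,0}(u_s)\leq2\delta s+C.\]
The density of $\nu_\beta$ is in $L^p$ for some $p>1$, so the ordinary Mabuchi
functional has finite slope along this ray. Li shows that such a ray is the
maximal ray of some $\phi$ with $\int A_X\MA(\phi)<\infty$, and that the slopes of
all the mixed energies are given by their non-Archimedean versions. In particular
$J(\phi)=1$.

Let $\mathcal X\to X\times\mathbf C$ be an equivariant modification over $0$ on
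which the central fibre and the strict transform of $D\times\mathbf C$ have simple
normal crossings. Consider the vertical divisor of log discrepancies of
$(X,(1-\beta)D)$. It defines a function $f$ on valuations, and a smooth metric on
it defines functions $f_s$ on $X$. By~\cite{BHJ19} the integral
$\int e^{f_s}d\nu_\beta$ grows at most polynomially in $s$. Therefore
\[ \Ent(\MA(u_s)|\nu_\beta)\geq\int f_s\MA(u_s)-o(s)=s\int f\MA(\phi)-o(s).\]
We have $f\geq f^0-v(D)$, where $f^0$ is the corresponding function for $X$ with
no boundary, and $f^0$ increases to $A_X$ as $\mathcal X$ varies. By
(\ref{eq:NA}) the slope of $\M_{\beta,0}$ along the ray is at least
$3\delta-C\beta$, which is a contradiction for small $\beta$.

So $\M$ is coercive by Proposition~\ref{prop:angle}, and Theorem~\ref{thm:main}
applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surf}]
Necessity is Auvray's inequality~\cite{Auv13}. Conversely, the class
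$P=-\hat S\alpha-c_1(K_X+D)$ satisfies $P^2=(K_X+D)^2>0$, $P\cdot\alpha>0$ and
$P\cdot D=cV>0$. By the assumption on negative curves it is K\"ahler.

For small $\delta>0$ the class $[\eta-\delta\theta]$ is still K\"ahler, and so is
the class $P-\delta\alpha$ associated to it in the same way. Chen's
theorem~\cite{Chen} on the J-functional of a surface then says that
$E^{\eta-\delta\theta}+(\hat S+2\delta)E$ is bounded below. Hence
$E^\eta+\hat SE$ is coercive, and by (\ref{eq:logt}) and (\ref{eq:entneg}) so is
$\M$. Finally $D$ has genus at least two, so $\M^D$ is coercive as well.
\end{proof}

For example, if $D\subset\mathbf P^1\times\mathbf P^1$ is a smooth curve of
bidegree $(d_1,d_2)$ with $d_1,d_2\geq3$, or a smooth ample curve in an abelian
surface, then every K\"ahler class contains a complete cscK metric on the
complement of $D$.

\begin{thebibliography}{99}

\bibitem{Aoi} T.~Aoi, A conical approximation of constant scalar curvature
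K\"ahler metrics of Poincar\'e type, preprint (2022).

\bibitem{AAS} V.~Apostolov, H.~Auvray and L.~M.~Sektnan, Extremal K\"ahler
Poincar\'e type metrics on toric varieties, \emph{J. Geom. Anal.} 31 (2021).

\bibitem{Auv13} H.~Auvray, Metrics of Poincar\'e type with constant scalar
curvature: a topological constraint, \emph{J. Lond. Math. Soc.} 87 (2013).

\bibitem{Auv17} H.~Auvray, Asymptotic properties of extremal K\"ahler metrics of
Poincar\'e type, \emph{Proc. Lond. Math. Soc.} 115 (2017).

\bibitem{Ber} R.~Berman, From Monge-Amp\`ere equations to envelopes and geodesic
rays in the zero temperature limit, \emph{Math. Z.} 291 (2019).

\bibitem{BBEGZ} R.~Berman, S.~Boucksom, P.~Eyssidieux, V.~Guedj and A.~Zeriahi,
K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties,
\emph{J. Reine Angew. Math.} 751 (2019).

\bibitem{BBJ} R.~Berman, S.~Boucksom and M.~Jonsson, A variational approach to
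the Yau-Tian-Donaldson conjecture, \emph{J. Amer. Math. Soc.} 34 (2021).

\bibitem{BDL17} R.~Berman, T.~Darvas and C.~H.~Lu, Convexity of the extended
K-energy and the large time behavior of the weak Calabi flow,
\emph{Geom. Topol.} 21 (2017).

\bibitem{BDL20} R.~Berman, T.~Darvas and C.~H.~Lu, Regularity of weak minimizers
of the K-energy and applications to properness and K-stability,
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53 (2020).

\bibitem{Blo} Z.~B\l ocki, On the uniform estimate in the Calabi-Yau theorem, II,
\emph{Sci. China Math.} 54 (2011).

\bibitem{BHJ17} S.~Boucksom, T.~Hisamoto and M.~Jonsson, Uniform K-stability,
Duistermaat-Heckman measures and singularities of pairs,
\emph{Ann. Inst. Fourier} 67 (2017).

\bibitem{BHJ19} S.~Boucksom, T.~Hisamoto and M.~Jonsson, Uniform K-stability and
asymptotics of energy functionals in K\"ahler geometry,
\emph{J. Eur. Math. Soc.} 21 (2019).

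\bibitem{BJ} S.~Boucksom and M.~Jonsson, On the Yau-Tian-Donaldson conjecture for
weighted cscK metrics, preprint (2025).

\bibitem{Chen} X.~X.~Chen, On the lower bound of the Mabuchi energy and its
application, \emph{Int. Math. Res. Not.} (2000).

\bibitem{CC1} X.~X.~Chen and J.~Cheng, On the constant scalar curvature K\"ahler
metrics (I): a priori estimates, \emph{J. Amer. Math. Soc.} 34 (2021);
arXiv:1712.06697.

\bibitem{CC2} X.~X.~Chen and J.~Cheng, On the constant scalar curvature K\"ahler
metrics (II): existence results, \emph{J. Amer. Math. Soc.} 34 (2021).

\bibitem{DZ} T.~Darvas and K.~Zhang, A YTD correspondence for constant scalar
curvature metrics, arXiv:2509.15173.

\bibitem{Don02} S.~K.~Donaldson, Scalar curvature and stability of toric
varieties, \emph{J. Differential Geom.} 62 (2002).

\bibitem{Gue} H.~Guenancia, K\"ahler-Einstein metrics: from cones to cusps,
\emph{J. Reine Angew. Math.} 759 (2020).

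\bibitem{Kob} R.~Kobayashi, K\"ahler-Einstein metric on an open algebraic
manifold, \emph{Osaka J. Math.} 21 (1984).

\bibitem{Li} C.~Li, Geodesic rays and stability in the cscK problem,
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).

\bibitem{Liu} J.~Liu, Disproof of the Yau-Tian-Donaldson conjecture,
arXiv:2608.19301.

\bibitem{OT} T.~Ohsawa and K.~Takegoshi, On the extension of $L^2$ holomorphic
functions, \emph{Math. Z.} 195 (1987).

\bibitem{RWN1} J.~Ross and D.~Witt Nystr\"om, Analytic test configurations and
geodesic rays, \emph{J. Symplectic Geom.} 12 (2014).

\bibitem{RWN2} J.~Ross and D.~Witt Nystr\"om, Envelopes of positive metrics with
prescribed singularities, \emph{Ann. Fac. Sci. Toulouse Math.} 26 (2017).

\bibitem{Sek} L.~M.~Sektnan, Blowing up extremal Poincar\'e type manifolds,
\emph{Math. Res. Lett.} 30 (2023).

\bibitem{Sz06} G.~Sz\'ekelyhidi, \emph{Extremal metrics and K-stability}, PhD
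thesis (2006); arXiv:math/0611002.

\bibitem{Sz08} G.~Sz\'ekelyhidi, Optimal test-configurations for toric varieties,
\emph{J. Differential Geom.} 80 (2008); arXiv:0709.2687.

\bibitem{TY} G.~Tian and S.-T.~Yau, Existence of K\"ahler-Einstein metrics on
complete K\"ahler manifolds and their applications to algebraic geometry, in
\emph{Mathematical aspects of string theory}, World Scientific (1987).

\bibitem{TZ} G.~Tian and K.~Zhang, On the geometry of K-semistable manifolds,
arXiv:2612.01921.

\bibitem{Tru} A.~Trusiani, A solution to the Yau-Tian-Donaldson conjecture
through special Fujita approximations, arXiv:2605.30063.

\bibitem{Zhe} K.~Zheng, Existence of constant scalar curvature K\"ahler cone
metrics, properness and geodesic stability, arXiv:1803.09506.

\end{thebibliography}

\end{document}
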